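\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Counting lattice points in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the error term in the Gauss sphere problem by $O(R^{1.2995})$, improving the exponent $55/42=1.3095\ldots$ of Bellotti and Kerr. If Dirichlet $L$-functions have no zeros in $\Re(s)>7/8$, the bound becomes $O(R^{1.2923})$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

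\section{Introduction}

Write $r_3(n)$ for the number of representations of $n$ as a sum of three integer squares, so that
\[
S(R)=\#\{\mathbf x\in\Z^3:\|\mathbf x\|\le R\}=\sum_{0\le n\le R^2}r_3(n)
\]
counts the lattice points in the ball of radius $R$ about the origin. The \emph{sphere problem} asks for which exponents $\theta$ we have
\begin{equation}\label{eq:sphere}
S(R)=\frac{4\pi}{3}R^3+O_\eps(R^{\theta+\eps}).
\end{equation}
One expects that $\theta=1$ is permissible. No smaller value is possible, since $r_3(n)$ has average order $2\pi\sqrt n$. In 1963, Chen~\cite{Chen} and Vinogradov~\cite{Vin} independently obtained $\theta=4/3$. Chamizo and Iwaniec~\cite{CI} reached $29/22$ by bringing in the relation between $r_3(n)$ and quadratic $L$-functions, and Heath-Brown~\cite{HBsphere} lowered this to $21/16$. His record stood until the recent work of Bellotti and Kerr~\cite{BK}, who proved \eqref{eq:sphere} with $\theta=55/42=1.30952\ldots$. Our main result takes the exponent below $13/10$.

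\begin{theorem}\label{thm:main}
The asymptotic formula \eqref{eq:sphere} holds with
\[
\theta=\frac{25756}{19821}=1.29942\ldots.
\]
\end{theorem}

A preprint of OpenAI~\cite{OAI} states that no Dirichlet $L$-function vanishes in the half-plane $\Re(s)>7/8$. With this input, Bellotti and Kerr~\cite[Theorem~1.2]{BK} obtain $\theta=1.30446\ldots$. Theorem~\ref{thm:main} is already stronger and uses no zero-free region. If we also take the half-plane as an input, we gain more.

\begin{theorem}\label{thm:zerofree}
Suppose that no quadratic Dirichlet $L$-function has a zero with $\Re(s)>7/8$. Then \eqref{eq:sphere} holds with
\[
\theta=\frac{29902}{23139}=1.29227\ldots.
\]
\end{theorem}

The conjectured value $\theta=1$ remains open.

Both proofs start from the exact formula $r_3(n)=2\pi\sqrt n\,\fS(n)$, in which the singular series $\fS(n)$ is essentially the value at $1$ of a quadratic $L$-function. Put $X=R^2$. As in \cite{CI}, the error term splits according to a scale $K$. For small $K$ one has to estimate sums of $\fS(n)$ over intervals of length $K$ near $X$, and for large $K$ the exponential sums
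\[
N^{-1/2}\sum_{n\asymp N}\fS(n)e(R\sqrt n),\qquad N=X/K^2.
\]
The unconditional estimates for the latter in \cite{CI,BK} contain a diagonal term $N^{1/4}$. In the range $X^{0.18}<K<X^{0.2}$, neither this term nor the character sum estimates of \cite{HBsphere,BK} are small enough to give $\theta=13/10$.

We truncate the singular series in both kinds of sum and control the tails by bounds for $L$-functions. Poisson summation turns the two truncated sums into the same object, the average of a short exponential sum over fractions $a/q$. After Weyl differencing the summand is non-negative. We may therefore enlarge the set of fractions, replacing $q$ by $dq$ and averaging over $d$ of size $P$. This inflates one diagonal term, but $d$ is a new variable which can be kept inside a later application of Cauchy's inequality. As a result, $N^{1/4}$ is replaced by $(N/P)^{1/4}$.

Several ingredients are taken from earlier work. The use of the quadratic large sieve in this problem is due to Heath-Brown~\cite{HBsphere}, and that of the Weyl bound and of Bourgain's exponent pair to Bellotti and Kerr~\cite{BK}. For $P=1$, our treatment of the exponential sum is a variant of \cite[Lemma~3.1]{CI} and \cite[Lemma~4.1]{BK}, which also apply Cauchy's inequality before and after a stationary phase transformation. Differencing along multiples of a modulus goes back to Heath-Brown's $q$-analogue of van der Corput's method~\cite{HBhybrid}. Enlarging a modulus by positivity and averaging over the extra factor is modelled on Iwaniec's averaging over the level~\cite{Iw}. For conditional results on the sphere problem see Chamizo and Crist\'obal~\cite{CC}, and for the related mean values of class numbers see Jia, Luo, Song and Xiong~\cite{JLSX}.

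\subsection*{Definitions and notation}
We set $e(x)=e^{2\pi ix}$ and $\widehat f(y)=\int f(x)e(-xy)\dd x$. The notation $n\sim N$ means $N\le n<2N$. Throughout, $X=R^2$ is large. A quantity is \emph{negligible} if it is $O(X^{-A})$ for an arbitrarily large fixed $A$. The number $\eps>0$ is arbitrarily small and need not be the same at each occurrence. Implied constants may depend on $\eps$ and $A$.

A \emph{weight} is a smooth function which is supported in a fixed compact subinterval of $(0,\infty)$ and whose derivative of each order $i\ge0$ is $O_i(1)$. Weights may depend on any of our parameters, and all estimates are uniform in them.

\section{The singular series for three squares}\label{sec:singular}

Let
\[
G(a,q)=\sum_{x \bmod q}e\Big(\frac{ax^2}{q}\Big),\qquad
A_q(n)=\frac1{q^3}\sum_{\substack{a\bmod q\\(a,q)=1}}G(a,q)^3e\Big(-\frac{an}{q}\Big).
\]
Since $|G(a,q)|\le\sqrt{2q}$ for $(a,q)=1$, we have $|A_q(n)|\le 3q^{-1/2}$. Bateman~\cite{Bat} proved that, for every $n\ge1$,
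\begin{equation}\label{eq:bateman}
r_3(n)=2\pi\sqrt n\,\fS(n),\qquad \fS(n)=\sum_{q=1}^\infty A_q(n),
\end{equation}
the series being convergent. In particular, $\fS(n)\ll n^\eps$. Fix a smooth function $V$ on $[0,\infty)$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $M\ge1$ we define the truncated series and its tail by
\[
\fS_M(n)=\sum_{q\ge 1}A_q(n)V(q/M),\qquad \fT_M(n)=\fS(n)-\fS_M(n).
\]
This section provides three bounds for the tail.

\begin{lemma}\label{lem:tail}
Let $1\le M\le X$.
\begin{enumerate}
\item[(i)] We have $\fT_M(n)\ll (nM)^\eps n^{1/6}M^{-1/2}$.
\item[(ii)] Under the hypothesis of Theorem~\ref{thm:zerofree}, we have $\fT_M(n)\ll (nM)^\eps M^{-1/8}$.
\item[(iii)] Fix an integer $\nu\ge1$. Let $\mathcal N$ be a set of integers in $[1,2X]$ whose squarefree parts are distinct and at most $Y$, where $1\le Y\le 2X$. Then
\[
\sum_{n\in\mathcal N}|\fT_M(n)|\ll X^\eps(\#\mathcal N)^{1-\frac1{2\nu}}\big(1+Y^{\frac1{2\nu}}M^{-1/2}\big).
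\]
\end{enumerate}
Parts (i) and (ii) hold for all $M\geq 1$.
\end{lemma}

We need the Weyl bound, first proved for quadratic characters of odd conductor by Conrey and Iwaniec~\cite{CoIw}, and the quadratic large sieve.

\begin{lemma}[{Petrow and Young \cite[Theorem~1.1]{PY}}]\label{lem:weyl}
If $\chi$ is a primitive character modulo $q$, then $L(\frac12+it,\chi)\ll(q(1+|t|))^{1/6+\eps}$.
\end{lemma}

\begin{lemma}[{Heath-Brown \cite[Corollary~2]{HBsieve}}]\label{lem:sieve}
As $\chi$ runs over the real primitive characters of conductor at most $Y$, we have, for any complex numbers $a_m$,
\[
\sum_\chi\Big|\sum_{m\le L}a_m\chi(m)\Big|^2\ll(YL)^\eps(Y+L)\sum_{m_1m_2=\square}|a_{m_1}a_{m_2}|.
\]
\end{lemma}

Let $\chi_n$ be the primitive quadratic character attached to $\Q(\sqrt{-n})$. It is non-principal and determines the squarefree part $n_0$ of $n$, and its conductor is at most $4n_0$.

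\begin{lemma}\label{lem:factor}
For $\Re(s)>1/2$ we have
\[
Z_n(s):=\sum_{q\ge1}\frac{A_q(n)}{q^s}=L(1+s,\chi_n)\sum_{d\ge1}\frac{c_n(d)}{d^s},
\qquad\text{where}\qquad
\sum_{d\ge1}|c_n(d)|d^{1/2-\eps}\ll n^\eps .
\]
\end{lemma}

\begin{proof}
The function $A_q(n)$ is multiplicative in $q$. Let $v_p$ be the $p$-adic valuation. For $p\nmid a$, the sum $G(a,p^i)$ depends only on $a\bmod p$ if $p$ is odd, and only on $a\bmod8$ if $p=2$. Hence $A_{p^i}(n)=0$ when $p$ is odd and $i>v_p(n)+1$, and also when $p=2$ and $i>v_2(n)+3$.

If $p\nmid2n$, the evaluation of the quadratic Gauss sum gives $A_p(n)=\chi_n(p)/p$. The Euler factor of $Z_n(s)/L(1+s,\chi_n)$ is then $1-p^{-2-2s}$, and these primes contribute a bounded factor to $\sum_d|c_n(d)|d^{1/2-\eps}$. If $p\mid2n$, the Euler factor is
\[
\big(1-\chi_n(p)p^{-1-s}\big)\sum_{i\le v_p(n)+3}A_{p^i}(n)p^{-is},
\]
which contributes a factor of at most $6(v_p(n)+4)$. The divisor bound completes the proof.
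\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
By Lemma~\ref{lem:factor}, $Z_n(s)$ continues holomorphically to $\Re(s)>-1/2$, and $Z_n(0)=\fS(n)$ by Abel's theorem. The Mellin transform $\widetilde V(s)$ decays rapidly on vertical lines, and its only pole is a simple one at $s=0$ with residue $1$. Therefore
\[
\fT_M(n)=-\frac1{2\pi i}\int_{(\sigma)}Z_n(s)\widetilde V(s)M^s\dd s\qquad(-\tfrac12<\sigma<0).
\]
For (i), we take $\sigma=-1/2+\eps$ and use Lemma~\ref{lem:weyl} with the Phragm\'en--Lindel\"of principle. For (ii), we take $\sigma=-1/8+\eps$. Under our hypothesis, $\log L(s,\chi_n)$ is holomorphic in $\Re(s)>7/8$. The Borel--Carath\'eodory and three circles theorems, applied as in \cite[Theorem~14.2]{Tit}, then give $L(\frac78+\eps+it,\chi_n)\ll(n(2+|t|))^\eps$, and (ii) follows.

We turn to (iii). Put $V_1(u)=V(u/2)-V(u)$, which is supported in $[1,4]$. By (i), we have $\fT_{M'}(n)\ll X^{-1/2}$ for $M'\ge X^2$, which is acceptable. It thus suffices to treat each of the $O(\log X)$ sums
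\[
\sum_qA_q(n)V_1(q/M')=\sum_dc_n(d)\sum_m\frac{\chi_n(m)}{m}V_1(dm/M'),\qquad M'=2^iM\le X^2 .
\]
Consider the terms with $d\sim d_0$, where $d_0\le4M'$, and set $L=M'/d_0$. By Lemma~\ref{lem:factor} and Mellin inversion, they are
\[
\ll X^\eps d_0^{-1/2}\int_\R|\widetilde V_1(it)|\,|B(t,\chi_n)|\dd t,
\qquad B(t,\chi)=\sum_{L/2<m\le4L}\frac{\chi(m)}{m^{1+it}}.
\]
Now $B(t,\chi)^\nu$ is a character sum of length $(4L)^\nu$ with coefficients $O(X^\eps L^{-\nu})$. There are $O(X^\eps L^\nu)$ pairs $m_1,m_2\le(4L)^\nu$ whose product is a square. Since the characters $\chi_n$ for $n\in\mathcal N$ are distinct, Lemma~\ref{lem:sieve} gives
\[
\sum_{n\in\mathcal N}|B(t,\chi_n)|^{2\nu}\ll X^\eps(1+YL^{-\nu}).
\]
We conclude by H\"older's inequality, noting that $d_0^{-1/2}(1+Y^{\frac1{2\nu}}L^{-1/2})\le1+Y^{\frac1{2\nu}}M^{-1/2}$.
\end{proof}

\section{Asymptotics for the lattice point count}\label{sec:count}

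Fix a real even Schwartz function $\rho$ such that $\widehat\rho$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
\[
\Omega(t)=\int_t^\infty\rho(u)\dd u,\qquad W(t)=\Omega(t)-\Omega(t/2).
\]
Then $W$ is a real Schwartz function with $2\pi iy\widehat W(y)=\widehat\rho(2y)-\widehat\rho(y)$, so $\widehat W$ is supported in $1/2\le|y|\le2$. Given $K\ge1$, we always write $N=X/K^2$. For a weight $w$, let
\[
\Sigma(K)=\sum_{n\ge1}\fS(n)W\Big(\frac{n-X}{K}\Big),\qquad
\Sigma^*(K)=N^{-1/2}\sum_{n\ge1}\fS(n)w(n/N)e(R\sqrt n).
\]
Finally, set
\[
\eta_1=\frac{5935}{39642}=0.149714\ldots,\qquad \eta_2=\frac{6763}{46278}=0.146138\ldots.
\]
Both theorems are consequences of the following main lemma.

\begin{lemma}\label{lem:main}
Let $\eta=\eta_1$, or let $\eta=\eta_2$ and assume the hypothesis of Theorem~\ref{thm:zerofree}. Then
\[
\Sigma(K)\ll X^{\eta+\eps}\quad(1\le K\le X^{2/9}),\qquad
\Sigma^*(K)\ll X^{\eta+\eps}\quad(X^{2/9}\le K\le X^{1/2}).
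\]
\end{lemma}

The remaining work is divided into four parts.
\begin{enumerate}
\item In Section~\ref{sec:smoothing}, we show that $S(R)-\frac{4\pi}3R^3$ is bounded by $R$ times a sum of $O(\log X)$ of the quantities $|\Sigma(K)|$ and $|\Sigma^*(K)|$ in Lemma~\ref{lem:main}, together with $O(R^{1+\eps})$.
\item In Section~\ref{sec:poisson}, we truncate the singular series and apply Poisson summation. For a weight $U$, put
\[
f(x)=U(x/K)e\Big(\frac X{4x}\Big),\qquad D(\alpha)=\sum_{v\in\Z}f(v+\alpha).
\]
Both truncated sums are then controlled by
\[
T(K,Q)=K^{-1/2}Q^{-3/2}\sum_{q\sim Q}\ \sum_{a\bmod q}|D(a/q)|.
\]
\item In Section~\ref{sec:fractions}, we prove that, for suitable parameters $J$ and $P$,
\[
T(K,Q)^4\ll X^\eps\Big(\Big(\frac{KQP}{J}\Big)^2+\frac NP+(NJ)^{110/194}(KP)^{139/194}\Big).
\]
\item In Section~\ref{sec:parameters}, we balance this against Lemma~\ref{lem:tail} and deduce Lemma~\ref{lem:main}.
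\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:zerofree}]
Part (1) and Lemma~\ref{lem:main} give \eqref{eq:sphere} with $\theta=1+2\eta$. We have $1+2\eta_1=25756/19821$ and $1+2\eta_2=29902/23139$.
\end{proof}

\subsection{Smoothing the lattice point count}\label{sec:smoothing}

\begin{lemma}\label{lem:smoothing}
We have
\[
S(R)-\frac{4\pi}3R^3\ll R\sum_{K\le X^{2/9}}|\Sigma(K)|+R\sum_{X^{2/9}\le K\le X^{1/2}}|\Sigma^*(K)|+R^{1+\eps},
\]
where each sum runs over $O(\log X)$ values of $K$, and the weight in $\Sigma^*(K)$ depends on $K$.
\end{lemma}

\begin{proof}
Let $C(K)=\sum_{n\ge0}r_3(n)\Omega((n-X)/K)$. Since $\Omega(t)-\mathbf 1_{t\le0}$ decays rapidly, we have $S(R)=C(1)+O(R^{1+\eps})$. For $K\le X^{2/9}$, the formula \eqref{eq:bateman} and the inequality $|\sqrt n-R|\le|n-X|/R$ give
\[
C(K)-C(2K)=2\pi R\,\Sigma(K)+O(X^\eps K^2/R)=2\pi R\,\Sigma(K)+O(1).
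\]
Summing over powers of two, we are left with $C(K_1)$, where $X^{2/9}\le K_1<2X^{2/9}$.

Put $\Delta=K_1/(2R)$ and
\[
\Theta(y)=\frac1{y\Delta}\int_{-R}^Rt\,\rho\Big(\frac{y-t}\Delta\Big)\dd t
=\int_{(y-R)/\Delta}^{(y+R)/\Delta}\Big(1-\frac{\Delta s}y\Big)\rho(s)\dd s .
\]
This is an even Schwartz function with $\Theta(0)\ll1$. Let $y\ge1$. If $|y-R|>\Delta X^\eps$, then $\Theta(y)$ and $\Omega((y^2-X)/K_1)$ both equal $\mathbf 1_{y\le R}+O(X^{-A}y^{-4})$, because $\int\rho(s)\dd s=1$ and $\int s\rho(s)\dd s=0$. If $|y-R|\le\Delta X^\eps$, then both equal $\Omega((y-R)/\Delta)+O(X^{2\eps}K_1/X)$. There are $O(X^{2\eps}RK_1)$ lattice points whose length lies in the second range, and $K_1^2/R\ll X^{-1/18}$. Hence
\[
C(K_1)=\sum_{\mathbf x\in\Z^3}\Theta(\|\mathbf x\|)+O(1).
\]
At a vector of length $u$, the Fourier transform of $\mathbf x\mapsto\Theta(\|\mathbf x\|)$ is
\[
\frac1u\int_\R y\Theta(y)\sin(2\pi uy)\dd y=\widehat\rho(\Delta u)\Big(-\frac{R\cos(2\pi Ru)}{\pi u^2}+\frac{\sin(2\pi Ru)}{2\pi^2u^3}\Big),
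\]
and at the origin it is $4\pi R^3/3$. Poisson summation and \eqref{eq:bateman} therefore yield
\[
C(K_1)=\frac{4\pi}3R^3-2R\sum_{n\ge1}\frac{\fS(n)}{\sqrt n}\cos(2\pi R\sqrt n)\,\widehat\rho(\Delta\sqrt n)+O(X^\eps).
\]
Only $n\le16X^{5/9}$ contribute. A smooth partition of unity splits the sum into the real parts of $O(\log X)$ sums $\Sigma^*(K)$ with $1\le N\le X^{5/9}$.
\end{proof}

\subsection{Applying Poisson summation to the truncated series}\label{sec:poisson}

For $1\le M\le X$, let $\Sigma_M(K)$ be the sum $\Sigma(K)$ with $\fS$ replaced by $\fS_M$. For $K\le M\le X$, let $\Sigma^*_M(K)$ be the sum $\Sigma^*(K)$ with $\fS$ replaced by $\fS_{M/K}$. The different truncation points make the two sums behave alike.

\begin{lemma}\label{lem:poisson}
Let $X^{1/10}\le K\le X^{2/5}$ and $E\ge1$. Suppose that $T(K,Q)\ll E$, uniformly for all weights $U$ and all $1\le Q\le16M/K$. Then $\Sigma_M(K)$ and $\Sigma_M^*(K)$ are $O(X^\eps E)$.
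\end{lemma}

Here and in the next subsection we use the stationary phase expansion in the following form.

\begin{lemma}[{see \cite[Theorems~7.7.1 and 7.7.6]{Hor}}]\label{lem:stationary}
Let $w$ be a weight, and let $I\subset(0,\infty)$ be a fixed compact interval containing a fixed neighbourhood of its support. Let $\phi$ be a smooth real function on $I$ with $\phi'\asymp1$, $|\phi''|\asymp1$ and $\phi^{(i)}\ll_i1$ for $i\ge1$. If $X^{1/10}\le F\le X$ and $A>0$, there is a weight $w^*$, supported in $\phi'(I)$, such that for all $t\in\R$
\[
\int w(u)e\big(F(\phi(u)-tu)\big)\dd u=F^{-1/2}w^*(t)\,e\big(F(\phi(u_t)-tu_t)\big)+O\big(X^{-A}(1+|t|)^{-2}\big),
\]
where $u_t$ is defined by $\phi'(u_t)=t$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:poisson}]
In $\Sigma_M(K)$ we may let $n$ run over $\Z$, at a negligible cost. Opening $\fS_M(n)$ and applying Poisson summation in $n$, we obtain
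\[
K\sum_{m\ge1}\ \sum_{\substack{h\in\Z\\(h,m)=1}}V\Big(\frac mM\Big)\frac{G(h,m)^3}{m^3}\,\widehat W\Big(\frac{Kh}m\Big)e\Big(-\frac{hX}m\Big).
\]
There is no term $h=0$, and the terms $h$ and $-h$ are complex conjugates. For $h>0$, the reciprocity law for Gauss sums \cite[Theorem~1.2.2]{BEW} reads
\[
\frac{G(h,m)}{\sqrt m}=\frac{e(1/8)}{\sqrt{2h}}\sum_{b=0}^{2h-1}e\Big(-\frac{mb^2}{4h}\Big).
\]
Thus $\mathbf 1_{(h,m)=1}G(h,m)^3m^{-3/2}$ is bounded and depends only on $m\bmod4h$. Put $q=4h$ and $m=a+vq$, and let $U_0(t)$ be the complex conjugate of $t^{-3/2}\widehat W(1/(4t))$ for $t>0$. This is a weight supported in $[1/8,1/2]$. Up to a negligible error, we find that
\[
\Sigma_M(K)\ll K^{-1/2}\sum_{q\le16M/K}q^{-3/2}\sum_{a\bmod q}\bigg|\sum_{x\in\Z+a/q}U_0\Big(\frac xK\Big)\overline V\Big(\frac{qx}M\Big)e\Big(\frac X{4x}\Big)\bigg|.
\]
To separate $q$ from $x$, we insert the Mellin inversion formula for $\overline V$ on the line $\Re(s)=1/\log X$. There we have $(qK/M)^{-s}\ll1$. Since the Mellin transform decays rapidly, the functions
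\[
t\mapsto(\log X)^{-1}(1+|s|)^2\,\widetilde{\overline V}(s)\,t^{-s}U_0(t)
\]
are weights, uniformly in $s$. Splitting $q$ into dyadic ranges gives $\Sigma_M(K)\ll X^\eps E$.

For the second sum, let $\psi(u)=w(u/N)e(R\sqrt u)$. Poisson summation gives
\[
\Sigma_M^*(K)\ll N^{-1/2}\sum_{q\le2M/K}q^{-3/2}\sum_{a\bmod q}\Big|\sum_{v\in\Z}\widehat\psi(v+a/q)\Big|.
\]
As $R\sqrt N=NK$, Lemma~\ref{lem:stationary} applies with $F=NK$, $\phi(u)=\sqrt u$ and $t=x/K$. It shows that
\[
\widehat\psi(x)=(N/K)^{1/2}U(x/K)e\Big(\frac X{4x}\Big)+O\big(X^{-A}(1+|x|)^{-2}\big)
\]
for some weight $U$. The claim again follows by a dyadic decomposition.
\end{proof}

\subsection{Bounds for the sum over fractions}\label{sec:fractions}

Trivially, $D(\alpha)\ll K$, and so
\begin{equation}\label{eq:trivial}
T(K,Q)\ll(KQ)^{1/2}.
\end{equation}
The next lemma is the main new estimate of the paper.

\begin{lemma}\label{lem:key}
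Let $X^{1/10}\le K\le X^{2/5}$ and $1\le Q\le X$. Let $J$ and $P$ be positive integers with $JP\le K/\log X$. If $P>1$, assume also that $J^3\le N$ and $K^2P^3\le N$. Then
\[
T(K,Q)^4\ll X^\eps\Big(\Big(\frac{KQP}{J}\Big)^2+\frac NP+(NJ)^{110/194}(KP)^{139/194}\Big).
\]
\end{lemma}

Bourgain~\cite[Theorem~6]{Bou} showed that $(\frac{13}{84}+\eps,\frac{55}{84}+\eps)$ is an exponent pair. Applying the $A$-process and then the $B$-process gives exponent pairs arbitrarily close to
\[
(\kappa,\lambda)=\Big(\frac{55}{194},\frac{110}{194}\Big).
\]
By the definition of an exponent pair \cite[Chapter~3]{GK}, this has the following consequence.

\begin{lemma}\label{lem:pair}
Fix a compact interval $I\subset(0,\infty)$ and $\eps>0$. There are $c_0>0$ and $i_0\ge1$ with the following property. Suppose that $1\ll Z\ll X$, that $X^{-1}\ll|\xi|\ll X$, and that $\varphi$ is real with $\varphi(Zt)=\xi(t^{2/3}+u(t))$ on $I$, where $|u^{(i)}(t)|\le c_0$ for $1\le i\le i_0$. Then, for every subinterval $I'$ of $I$,
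\[
\sum_{z/Z\in I'}e(\varphi(z))\ll X^\eps\Big(\frac{|\xi|}Z\Big)^\kappa Z^\lambda+\frac Z{|\xi|}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We begin with Weyl differencing. Define the non-negative function
\[
H(\alpha)=\frac1J\sum_{v\in\Z}\Big|\sum_{i=1}^Jf(v+\alpha+2i)\Big|^2
=\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)\sum_{v\in\Z}\Phi_j(v+\alpha),
\]
where $\Phi_j(x)=f(x+j)\overline{f(x-j)}$. We have $JD(\alpha)=\sum_v\sum_if(v+\alpha+2i)$, in which only $O(K)$ values of $v$ occur. Hence $|D(\alpha)|^2\ll KJ^{-1}H(\alpha)$, and Cauchy's inequality gives
\[
T(K,Q)^2\ll\frac1{QJ}\sum_{q\sim Q}\ \sum_{a\bmod q}H(a/q).
\]
Every fraction with denominator $q$ can be written with denominator $dq$. As $H\ge0$, we may therefore replace $q$ by $dq$ and average over the $P$ integers $d\sim P$. This yields
\begin{equation}\label{eq:enlarged}
T(K,Q)^2\ll\frac1{QJP}\sum_{q\sim Q}\sum_{d\sim P}\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)\sum_{m\in\Z}\Phi_j\Big(\frac m{dq}\Big).
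\end{equation}
The term $j=0$ contributes $O(KQP/J)$, which accounts for the first term in the lemma. Since $\Phi_{-j}=\overline{\Phi_j}$, it remains to bound the contribution of the $j<J$ in a range $j\sim J_1$, where $1\le J_1\le J$. We set
\[
F=NJ_1,\qquad Z=\frac F{KP},\qquad\beta=\Big(\frac{J_1}K\Big)^2\le\frac1{(\log X)^2}.
\]

\medskip

By Poisson summation, the sum over $m$ in \eqref{eq:enlarged} equals $dq\sum_{i\in\Z}\widehat\Phi_j(idq)$. The phase of $\Phi_j(x)$ is $-Xj/(2(x^2-j^2))$. Substituting $x=Ku$, we apply Lemma~\ref{lem:stationary} with
\[
\phi(u)=-\frac{j/(2J_1)}{u^2-(j/K)^2},\qquad t=\frac{Ky}F.
\]
We obtain weights $w_j$ such that
\[
\widehat\Phi_j(y)=KF^{-1/2}w_j(Ky/F)\,e(-g(j,y))+O\big(X^{-A}(1+|y|)^{-2}\big),
\]
where $g(j,y)$ is the critical value of $Xj/(2(x^2-j^2))+yx$ for $x>j$. Writing $s=j^2/x^2$ at the critical point, we have
\[
\Big(\frac{j^2y}X\Big)^{2/3}=\frac s{(1-s)^{4/3}},\qquad g(j,y)=\frac X{4j}\cdot\frac{6s-2s^2}{(1-s)^2}.
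\]
Inverting the first relation near $s=0$ shows that
\begin{equation}\label{eq:g}
g(j,y)=\frac X{4j}\,u\Psi(u),\qquad u=\Big(\frac{j^2y}X\Big)^{2/3},
\end{equation}
for a fixed real-analytic function $\Psi(u)=6+2u+O(u^2)$ on a neighbourhood of $0$.

We now collect the terms according to $z=iq$. The weights $w_j$ force $z\asymp Z$, so we may assume that $Z\gg1$. Each $z$ arises from $O(X^\eps)$ pairs $(i,q)$. Up to a negligible error, the contribution of $j\sim J_1$ to \eqref{eq:enlarged} is therefore
\[
\ll\frac{X^\eps K}{JF^{1/2}}\sum_{z\asymp Z}\bigg|\sum_{\substack{j\sim J_1\\j<J}}\sum_{d\sim P}\frac dP\Big(1-\frac jJ\Big)w_j\Big(\frac{Kdz}F\Big)e(-g(j,dz))\bigg|.
\]
We apply Cauchy's inequality in $z$, keeping both $j$ and $d$ inside, and remove the weights by partial summation. This gives
\begin{equation}\label{eq:afterCauchy}
T(K,Q)^4\ll X^\eps\Big(\Big(\frac{KQP}J\Big)^2+\max_{J_1}\frac{K\,\Xi}{PJ^2}+1\Big),
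\qquad
\Xi=\sum_{\substack{j_1,j_2\sim J_1\\d_1,d_2\sim P}}\max_{I'}\Big|\sum_{z/Z\in I'}e(\varphi(z))\Big|.
\end{equation}
Here $\varphi(z)=g(j_1,d_1z)-g(j_2,d_2z)$, and $I'$ runs over the subintervals of a fixed compact interval $I\subset(0,\infty)$. The term $1$ is harmless, since $N/P\ge1$ under our assumptions.

\medskip

To describe the phase, put
\[
b_i=\Big(\frac{j_i^2d_iZ}X\Big)^{2/3}\asymp\beta,\qquad
a_i=\frac{Xb_i}{4j_i}=\frac14\big(XZ^2j_id_i^2\big)^{1/3}\asymp F\qquad(i=1,2).
\]
By \eqref{eq:g}, we have $g(j_i,d_iZt)=a_it^{2/3}\Psi(b_it^{2/3})$. Therefore
\begin{align}
\varphi(Zt)&=(a_1-a_2)t^{2/3}\Psi(b_1t^{2/3})+a_2t^{2/3}\big(\Psi(b_1t^{2/3})-\Psi(b_2t^{2/3})\big)\notag\\
&=\xi_1\big(t^{2/3}+O(\beta)\big)+\xi_2\big(t^{4/3}+O(\beta)\big),\label{eq:phase}
\end{align}
where $\xi_1=6(a_1-a_2)$ and $\xi_2=2a_2(b_1-b_2)$. Every fixed derivative in $t$ of the two error terms is also $O(\beta)$. Let $c>0$ be a sufficiently small constant depending on $\eps$. We distinguish three types of quadruples $(j_1,d_1,j_2,d_2)$.

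First, suppose that $\xi_1=\xi_2=0$. Then $j_1=j_2$ and $d_1=d_2$. These quadruples contribute $O(J_1PZ)$ to $\Xi$, and hence $O(N/P)$ to $K\Xi/(PJ^2)$.

Second, suppose that $\xi_1\ne0$ and $|\xi_2|\le c|\xi_1|$. The integers $j_1d_1^2$ and $j_2d_2^2$ are then distinct, so that $F/(J_1P^2)\ll|\xi_1|\ll F$. By \eqref{eq:phase} and Lemma~\ref{lem:pair}, the sum over $z$ is
\[
\ll X^\eps(KP)^\kappa Z^\lambda+\frac{J_1P}K\ll X^\eps(KP)^\kappa Z^\lambda .
\]
There are $O(J^2P^2)$ quadruples, so their contribution to $K\Xi/(PJ^2)$ is
\[
\ll X^\eps(KP)^{1+\kappa}Z^\lambda\ll X^\eps(NJ)^\lambda(KP)^{1+\kappa-\lambda}.
\]
This is the third term in the lemma.

Third, suppose that $|\xi_2|>c|\xi_1|$. If $j_1=j_2$ or $d_1=d_2$, then $|b_1-b_2|/\beta\asymp|a_1-a_2|/F$ and so $\xi_2\ll\beta|\xi_1|$, which is impossible for large $X$. Thus $j_1\ne j_2$ and $P>1$, and the additional hypotheses are available. We have
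\[
1\le|j_1-j_2|=\frac X4\Big|\frac{b_1}{a_1}-\frac{b_2}{a_2}\Big|\ll\frac X{F^2}\big(|\xi_2|+\beta|\xi_1|\big)\ll\frac{|\xi_2|}{N\beta},
\]
and hence
\[
1\le N\beta\ll|\xi_2|\ll F\beta .
\]
Moreover, $\xi_1\ll F\beta$ confines $j_1$ to an interval of length $O(\beta J_1)$ once $j_2,d_1,d_2$ are given. The number of quadruples of this type is therefore $O(J_1P^2(1+\beta J_1))$.

By \eqref{eq:phase}, the function
\[
h(t)=\frac{t^{4/3}}{\xi_2}\frac{\mathrm d^2}{\mathrm dt^2}\varphi(Zt)=-\frac{2\xi_1}{9\xi_2}+\frac49t^{2/3}+O(\beta)
\]
is bounded on $I$ and satisfies $h'(t)\asymp1$. The integers $z$ with $|h(z/Z)|<|\xi_2|^{-1/3}$ number $O(Z|\xi_2|^{-1/3}+1)$. For $|\xi_2|^{-1/3}\le\delta\ll1$, those with $|h(z/Z)|\sim\delta$ lie in at most two intervals of length $O(\delta Z)$, on which $|\varphi''(z)|\asymp\delta|\xi_2|Z^{-2}$. By the second derivative test \cite[Theorem~2.2]{GK}, they contribute
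\[
\ll\delta^{3/2}|\xi_2|^{1/2}+Z(\delta|\xi_2|)^{-1/2}+1.
\]
Summing over dyadic $\delta$, we see that the sum over $z$ is $O\big(X^\eps((F\beta)^{1/2}+Z(N\beta)^{-1/3})\big)$. The quadruples of the third type thus contribute to $\Xi$ at most a constant times
\[
X^\eps J_1P^2\Big(1+\frac{J_1^3}{K^2}\Big)\bigg(\Big(\frac{NJ_1^3}{K^2}\Big)^{1/2}+\frac{NJ_1}{KP}\Big(\frac{K^2}{NJ_1^2}\Big)^{1/3}\bigg).
\]
This increases with $J_1$, so we may put $J_1=J$. The contribution to $K\Xi/(PJ^2)$ is then
\[
\ll X^\eps\,\frac NP\bigg(\Big(\frac{JP^4}N\Big)^{1/2}+\Big(\frac{J^7P^4}{NK^4}\Big)^{1/2}+\Big(\frac{K^2P^3}{NJ^2}\Big)^{1/3}+\Big(\frac{J^7P^3}{NK^4}\Big)^{1/3}\bigg).
\]
Our hypotheses give $JP^4\le KP^3\le N$, $K^2P^3\le N$ and $J^7P^3\le J^7P^4\le J^3K^4\le NK^4$. Hence this is $O(X^\eps N/P)$, and the lemma follows from \eqref{eq:afterCauchy}.
\end{proof}

\subsection{Choosing the parameters}\label{sec:parameters}

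From now on we write $K=X^k$ and $M=X^\mu$, and $\eta$ is as in Lemma~\ref{lem:main}. In both cases $7/48<\eta<3/20$.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The trivial bounds $\Sigma(K)\ll X^\eps K$ and $\Sigma^*(K)\ll X^\eps N^{1/2}$ allow us to assume that $\eta\le k\le1/2-\eta$. Put $k_0=6\eta/5$ if $\eta=\eta_1$, and $k_0=\eta+1/18$ if $\eta=\eta_2$. We choose $\mu$ as follows.
\[
\begin{array}{c|c|c|c|c}
\text{Case}&\eta&\text{range of }k&\mu&\text{part of Lemma~\ref{lem:tail}}\\\hline
\mathrm{I}&\eta_1&\eta\le k\le8\eta/7&1/4&\text{(iii) with }\nu=4\\
\mathrm{II}&\eta_1&8\eta/7\le k\le k_0&1/3&\text{(iii) with }\nu=3\\
\mathrm{III}&\eta_2&\eta\le k\le k_0&8(k-\eta)&\text{(ii)}\\
\mathrm{IV}&\eta_1,\eta_2&k_0\le k\le2/9&2k+1/3-2\eta&\text{(i)}\\
\mathrm{V}&\eta_1,\eta_2&2/9\le k\le1/2-\eta&1-k-2\eta&\text{(iii) with }\nu=1
\end{array}
\]
Cases I--IV concern $\Sigma(K)$, and Case V concerns $\Sigma^*(K)$.

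We first bound the tails. In $\Sigma(K)-\Sigma_M(K)$, the terms with $|n-X|>KX^\eps$ are negligible. The remaining integers have distinct squarefree parts, since two integers exceeding $X/2$ with the same squarefree part differ by at least $X^{1/2}$. Apart from a factor $X^\eps$, Lemma~\ref{lem:tail} thus bounds $\Sigma(K)-\Sigma_M(K)$ in Cases I--IV by
\[
K^{7/8},\qquad K^{5/6},\qquad KM^{-1/8},\qquad KX^{1/6}M^{-1/2},
\]
respectively. Each of these is at most $X^\eta$.

In Case V, we have $M/K=NX^{-2\eta}\ge1$. We write $n=n_0\ell^2$ with $n_0$ squarefree, and apply Lemma~\ref{lem:tail}(iii) for each $\ell$, with $Y\asymp N/\ell^2$. This gives
\[
\Sigma^*(K)-\Sigma_M^*(K)\ll X^\eps N^{-1/2}\sum_{\ell\ll N^{1/2}}\Big(\frac{N^{1/2}}\ell+\frac N{\ell^2}\Big(\frac KM\Big)^{1/2}\Big)\ll X^{\eta+\eps}.
\]

\medskip

By Lemma~\ref{lem:poisson}, it remains to show that $T(K,Q)\ll X^{\eta+\eps}$ for $Q\le16M/K$. If $\mu\le2\eta$, this follows from \eqref{eq:trivial}, which settles Case I. Otherwise, we apply Lemma~\ref{lem:key} with $P=\lceil X^\varpi\rceil$ and $J=\lceil X^\gamma\rceil$, where
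\[
\varpi=\max\{0,\,1-2k-4\eta\},\qquad\gamma=\mu+\varpi-2\eta .
\]
The first two terms in that lemma are then $O(X^{4\eta})$. The third is $O(X^{4\eta})$ provided that $110(1-2k+\gamma)+139(k+\varpi)\le776\eta$, that is,
\begin{alignat}{2}
110\mu-81k+110&\le996\eta&\qquad&\text{if }\varpi=0,\label{eq:cond0}\\
110\mu-579k+359&\le1992\eta&&\text{if }\varpi>0.\label{eq:cond1}
\end{alignat}
The hypotheses of Lemma~\ref{lem:key} hold for large $X$ if
\begin{equation}\label{eq:side}
\gamma+\varpi-k\le-10^{-3},\qquad\text{and}\qquad\gamma\le1/6\ \text{ whenever }\varpi>0.
\end{equation}
Indeed, if $\varpi>0$, then $N>X^{4\eta}>X^{7/12}$, while $J^3\ll X^{1/2}$. Also, $K^2P^3/N\ll X^{2-2k-12\eta}\le X^{2-14\eta}$, and $2-14\eta<0$. We now check \eqref{eq:cond0}--\eqref{eq:side} in the remaining cases.

In Case II we have $\varpi>0$. The left-hand side of \eqref{eq:cond1} is at most $1187/3-4632\eta_1/7<297$, whereas $1992\eta_1>298$. Moreover,
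\[
\gamma=\tfrac43-2k-6\eta<0.1,\qquad\gamma+\varpi-k=\tfrac73-5k-10\eta<-0.01.
\]

In Case III we have $\varpi\ge8/9-6\eta_2>0$. Condition \eqref{eq:cond1} reads $301k+359\le2872\eta$, and it holds with equality at $k=k_0$ by the definition of $\eta_2$. Moreover,
\[
\gamma=1+6k-14\eta\le\tfrac43-8\eta<\tfrac16,\qquad\gamma+\varpi-k=2+3k-18\eta\le\tfrac{13}6-15\eta<-0.02.
\]

In Case IV with $\varpi>0$, condition \eqref{eq:cond1} reads $1187/3-359k\le2212\eta$. It holds with equality at $k=k_0$, for both $\eta=\eta_1$ and $\eta=\eta_2$, and hence for all $k\ge k_0$. Moreover,
\[
\gamma=\tfrac43-8\eta<\tfrac16,\qquad\gamma+\varpi-k=\tfrac73-3k-12\eta\le\tfrac73-3k_0-12\eta<-0.002.
\]

In Case IV with $\varpi=0$, condition \eqref{eq:cond0} reads $139k+440/3\le1216\eta$. In Case V we always have $\varpi=0$, and \eqref{eq:cond0} reads $220-191k\le1216\eta$. In both inequalities the left-hand side is largest at $k=2/9$, where it equals
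\[
\frac{1598}9<177.6<1216\eta_2 .
\]
Finally, $\gamma-k$ equals $k+1/3-4\eta$ in Case IV and $1-2k-4\eta$ in Case V. Both are at most $5/9-4\eta<-0.02$. This verifies \eqref{eq:side} and completes the proof.
\end{proof}

\end{document}
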